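# Metastability and time scales for parabolic equations with generic drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the equation $\partial_tu_\epsilon=b\cdot\nabla u_\epsilon+\epsilon\Delta u_\epsilon$ on the torus, where $b$ is a gradient-like Morse–Smale vector field. No Gibbs invariant measure is assumed. For generic $b$, in every dimension, we find all critical time scales and the limit of $u_\epsilon$ at and between them. The limits are computed from transition rates $c\,\epsilon^{\gamma}e^{-V/\epsilon}$, where $V$ is the Freidlin–Wentzell quasi-potential. Nothing is assumed about the paths realizing $V$. They may stop at any number of unstable equilibria, and $\gamma$ is an explicit sum over these stops. Such broken paths cannot be removed by perturbing the drift. On an open set of two-dimensional drifts, the optimal path meets only ordinary saddles and yet the mean transition time is generically $C\epsilon^{-1/2}e^{V/\epsilon}$.

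## 1. Introduction

This article concerns the small-$\epsilon$ behavior of the solution of

$$\partial_tu_\epsilon=\mathscr L_\epsilon u_\epsilon,\qquad u_\epsilon(0,\cdot)=u_0,\qquad \mathscr L_\epsilon=b\cdot\nabla+\epsilon\Delta, \tag{1.1}$$

on $\mathbb T^d$, with $u_0$ continuous. We have $u_\epsilon(t,x)=\mathbb E_x[u_0(X_t)]$, where $dX_t=b(X_t)\,dt+\sqrt{2\epsilon}\,dB_t$. When the flow of $b$ has several sinks, $u_\epsilon$ evolves on several exponentially long time scales.

### 1.1. Multi-scale structure of the solution

Landim, Lee and Seo [11] found the limit of $u_\epsilon$ on every time scale when $X$ has a Gibbs invariant measure with a Morse potential. For other drifts, Freidlin–Wentzell theory [7] gives the time scales only up to factors $e^{o(1/\epsilon)}$. This does not identify the limit at a critical scale. Kim and Seo [10] describe the construction of the hierarchy without an explicit invariant measure as a central open problem.

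We solve this problem, with sharp time scales, for generic gradient-like Morse–Smale drifts. The solution is approximated uniformly in time by a Markov chain on the sinks, with rates $c\,\epsilon^\gamma e^{-V/\epsilon}$.

### 1.2. Broken optimal paths

In the Gibbs case a transition climbs from a sink to a saddle and rolls down. In general the cheapest route may climb to an unstable equilibrium, roll down to another one, climb again, and so on.

The exponent $\gamma$ has a simple explanation. A stay of duration $T$ near an unstable equilibrium has probability of order $e^{-\Lambda T}$, where $\Lambda$ is the sum of the unstable eigenvalues. Leaving after the finite time $T$ costs an extra action $ce^{-\mu T}$. A stop therefore contributes

$$\int e^{-\Lambda T}\exp\{-ce^{-\mu T}/\epsilon\}\,dT\asymp\epsilon^{\Lambda/\mu}.$$

Each dimension of the family of optimal arcs, time translations included, contributes $\epsilon^{-1/2}$. These powers cancel only for the classical route.

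### 1.3. Related works

The Eyring–Kramers law was proved for gradient drifts in [6], and for non-reversible diffusions with a Gibbs measure in [15, 16]. Without a Gibbs measure, dimension one is treated in [13]. Le Peutrec, Michel and Nectoux [17] treat the exit through a non-characteristic boundary when the quasi-potential is smooth.

Bouchet and Reygner [5] formally derived an Eyring–Kramers formula for one climb to one saddle, under assumptions they expected to be generic. Maier and Stein [18] predicted anomalous powers of $\epsilon$ for escape over a repeller. Polynomially rare transitions in planar heteroclinic networks are studied in [1].

Several ideas below come from elsewhere.

- The boundary value problem near an equilibrium is Shilnikov's [23].
- Sign conditions at the corners of broken Hamiltonian orbits appear in [4, 24].
- The integration over $T$ is that of instanton calculus [3].
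- Testing a function on unstable discs is standard in hyperbolic dynamics [8].
- Making a minimizer unique by a perturbation follows Mañé [19].
- The passage to the hierarchy through resolvents follows [11, 12].

### 1.4. What is new

We derive the structure of the optimal paths from genericity instead of assuming it. We then carry a sharp estimate backwards through an arbitrary broken path, including its non-compact families of downhill orbits. We do not treat periodic orbits, and we do not give the constants $c$ in closed form.

## 2. Main result on the parabolic equation

### 2.1. Drift and optimal chains

Let $d\ge2$. Let $\mathfrak X$ be the set of smooth vector fields on $\mathbb T^d$ with two properties: the chain recurrent set of the flow $\Phi_t$ consists of finitely many hyperbolic equilibria, and stable and unstable manifolds meet transversally. This set is open in the $C^\infty$ topology. Denote by $\mathcal M_0$ the set of sinks, assumed to have at least two elements, and by $\mathcal D(m)$ the basin of $m$.

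Write $\sigma\succeq\sigma'$ if $\mathcal W^u(\sigma)$ meets $\mathcal W^s(\sigma')$. We use three consequences of the inclination lemma [21].

- The relation $\succeq$ is a partial order.
- The set $\overline{\mathcal W^u(\sigma)}=\bigcup_{\sigma'\preceq\sigma}\mathcal W^u(\sigma')$ is an attractor.
- A disc transversal to $\mathcal W^s(\sigma)$ at a point is transversal to all stable manifolds near that point, and so are $C^1$-close discs.

Let $k(\sigma)$ be the number of eigenvalues of $Db(\sigma)$ with positive real part. Let $\Lambda(\sigma)$ be their sum and $\lambda(\sigma)$ the least of their real parts. Let $\kappa(\sigma)$ be the least absolute value of the real parts of the other eigenvalues. Here $\min\varnothing=\infty$.

The action of a path is $I(\psi)=\frac14\int|\dot\psi-b(\psi)|^2dt$, and $V(x,y)$ is its infimum over paths from $x$ to $y$. Minimizers solve

$$\dot x=b(x)+2p,\qquad \dot p=-Db(x)^{\top}p. \tag{2.1}$$

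A *piece* is a non-constant solution of (2.1) going from $(\sigma,0)$ at time $-\infty$ to $(\sigma',0)$ at time $+\infty$, where $\sigma,\sigma'$ are equilibria. It is *downhill* if $p\equiv0$ and *uphill* otherwise. Its action is $\int|p|^2dt$. An uphill piece cannot end at a sink.

A *chain* is a finite concatenation of pieces. A chain from $\sigma$ to $\sigma'$ is *optimal* if its action is $V(\sigma,\sigma')$.

**Theorem 2.1.** *There is a residual set $\mathfrak X_*\subset\mathfrak X$ such that, for $b\in\mathfrak X_*$ and distinct sinks $m,m'$, optimal chains from $m$ to $m'$ exist and all have the same uphill pieces $\phi_1,\dots,\phi_n$.*

The set $\mathfrak X_*$ is defined in Section 4. Let $\phi_i$ go from $\sigma_{i-1}'$ to $\sigma_i$, so that $\sigma_0'=m$ and $\sigma_i\succeq\sigma_i'$, with $\sigma_n'=m'$.

The pair $(m,m')$ is *direct* if no optimal chain visits a third sink. For a direct pair let $\gamma(m,m')=\gamma_1+\dots+\gamma_n$, where

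$$\gamma_i=\begin{cases}\dfrac{\Lambda(\sigma_i)}{\min\{\lambda(\sigma_i),\kappa(\sigma_i)\}}-\dfrac12&\text{if }\sigma_i=\sigma_i',\\[3mm] \dfrac{\Lambda(\sigma_i)}{\lambda(\sigma_i)}+\dfrac{\Lambda(\sigma_i')}{\kappa(\sigma_i')}-\dfrac{k(\sigma_i)-k(\sigma_i')+1}{2}&\text{otherwise.}\end{cases} \tag{2.2}$$

Since $\Lambda\ge k\lambda$, we have $\gamma\ge0$. Equality holds exactly when $n=1$ and $k(\sigma_1)=1$.

### 2.2. Multi-scale structure

Given constants $c(m,m')>0$, let $\mathbf y^\epsilon$ be the Markov chain on $\mathcal M_0$ which jumps along direct pairs at the rates

$$r_\epsilon(m,m')=c(m,m')\,\epsilon^{\gamma(m,m')}e^{-V(m,m')/\epsilon}. \tag{2.3}$$

It is irreducible, and any two products of its rates are asymptotically comparable. Write $a_\epsilon\prec a'_\epsilon$ for $a_\epsilon/a'_\epsilon\to0$. The theory of finite chains ([14], [2, Theorem 3.1]) then provides:

- time scales $1=\theta_\epsilon^{(0)}\prec\theta_\epsilon^{(1)}\prec\dots\prec\theta_\epsilon^{(\mathfrak q)}\prec\theta_\epsilon^{(\mathfrak q+1)}=\infty$;
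- families $\mathscr V^{(p)}$ of disjoint subsets of $\mathcal M_0$, the first consisting of all singletons and the last of one set;
- probability measures $\pi_{\mathcal M}$ on the sets $\mathcal M\in\mathscr V^{(p)}$;
- probability weights $\mathfrak a^{(p-1)}(m,\mathcal M)$, equal to $1$ if $m\in\mathcal M$;
- Markov semigroups $p^{(p)}_t$ on $\mathscr V^{(p)}$, for $1\le p\le\mathfrak q$.

Started from $m$, the law of $\mathbf y^\epsilon$ at times between $\theta_\epsilon^{(p-1)}$ and $\theta_\epsilon^{(p)}$, and at the time $t\theta_\epsilon^{(p)}$, converges respectively to

$$\Pi^{(p-1)}(m,\cdot)=\sum_{\mathcal M}\mathfrak a^{(p-1)}(m,\mathcal M)\,\pi_{\mathcal M},\qquad \Pi_t^{(p)}(m,\cdot)=\sum_{\mathcal M,\mathcal M'}\mathfrak a^{(p-1)}(m,\mathcal M)\,p_t^{(p)}(\mathcal M,\mathcal M')\,\pi_{\mathcal M'}.$$

Moreover $\Pi_t^{(p)}\to\Pi^{(p)}$ as $t\to\infty$. The time scales are subtraction-free rational functions of the rates. They can therefore be taken of the form $\epsilon^{-\alpha_p}e^{d_p/\epsilon}$.

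**Theorem 2.2.** *Let $b\in\mathfrak X_*$. There are constants $c(m,m')>0$ such that, for all continuous $u_0$, all $x\in\mathcal D(m)$ and all $t_\epsilon\to\infty$,*

$$\lim_{\epsilon\to0}\,\sup_{t\ge t_\epsilon}\big|u_\epsilon(t,x)-\mathbb E_m[u_0(\mathbf y^\epsilon_t)]\big|=0 .$$

*In particular:*

*(a) for $1\le p\le\mathfrak q$ and $t>0$, $\;u_\epsilon(t\theta_\epsilon^{(p)},x)\to\sum_{m'}\Pi_t^{(p)}(m,m')u_0(m')$;*

*(b) for $1\le p\le\mathfrak q+1$ and $\theta_\epsilon^{(p-1)}\prec\varrho_\epsilon\prec\theta_\epsilon^{(p)}$, $\;u_\epsilon(\varrho_\epsilon,x)\to\sum_{m'}\Pi^{(p-1)}(m,m')u_0(m')$.*

## 3. Main results on metastability

### 3.1. Transition rates

The valley $\mathcal E(m)$ is a small closed ellipsoid around $m$, specified in Section 7. Let $\mathcal E$ be the union of the valleys and $\tau_{\mathcal E}$ its hitting time. Let $\tau_m$ be the hitting time of $\mathcal E\setminus\mathcal E(m)$, and let $R_\epsilon(m)$ be the total jump rate of $\mathbf y^\epsilon$ at $m$.

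**Theorem 3.1.** *Let $b\in\mathfrak X_*$, with the constants of Theorem 2.2. Uniformly in $x\in\mathcal E(m)$, and for every direct pair $(m,m')$,*

$$\mathbb E_x[\tau_m]\sim\frac1{R_\epsilon(m)},\qquad \mathbb P_x[X_{\tau_m}\in\mathcal E(m')]\sim\frac{r_\epsilon(m,m')}{R_\epsilon(m)} .$$

*Moreover $R_\epsilon(m)\tau_m$ converges in law to a standard exponential variable.*

The next result shows that broken chains are not exceptional.

**Theorem 3.2.** *For $d=2$ there is a nonempty open set $\mathcal U\subset\mathfrak X$ of drifts with two sinks $m,m'$, for which every optimal chain from $m$ to $m'$ has two uphill pieces, each ending at a saddle of index one. For $b\in\mathcal U\cap\mathfrak X_*$ there is $C>0$ such that*

$$\mathbb E_m[\tau_m]\sim C\,\epsilon^{-1/2}e^{V(m,m')/\epsilon}.$$

### 3.2. Structure of the proof

Section 4 proves Theorem 2.1. Section 5 analyses the passage near one equilibrium. Section 6 estimates hitting probabilities by backward induction along the chain. Section 7 deduces Theorem 3.1 and a resolvent estimate valid at all exponential time scales. Theorems 2.2 and 3.2 are proved in Sections 8 and 9.

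## 4. Analysis of optimal chains

### 4.1. Preliminary results

Let $\mathcal K(\sigma,\sigma')=\{x:V(\sigma,x)+V(x,\sigma')=V(\sigma,\sigma')\}$.

**Lemma 4.1.** *(1) Every point of $\mathcal K(\sigma,\sigma')$ lies on an optimal chain from $\sigma$ to $\sigma'$. Two such chains which share a non-equilibrium point share the piece through it. A path $\psi$ on $[0,L]$ with $V(\sigma,\psi_0)+I(\psi)+V(\psi_L,\sigma')=V(\sigma,\sigma')$ rests at an equilibrium or is a time interval of such a piece.*

*(2) If $b_j\to b$, optimal chains for $b_j$ between the continuations of $\sigma$ and $\sigma'$ converge along a subsequence to an optimal chain for $b$. In particular $V(\sigma,\sigma')$ is continuous in $b$.*

Convergence means that each limiting piece is a locally uniform limit of time translates, and that the remaining time is spent near the equilibria of the limit.

*Proof.* A path of small action is a pseudo-orbit. Since the chain recurrent set is finite, two things have a cost bounded below, uniformly near $b$. One is to stay for a long time outside a given neighborhood of the equilibria. The other is to start very close to an equilibrium, leave a given ball, and return very close.

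Apply this to the chains in (2), or to minimizers on $[0,T]$, $T\to\infty$, from $\sigma$ to $x$ and from $x$ to $\sigma'$. They solve (2.1) with bounded momenta and are asymptotically minimizing. Hence they spend a bounded time away from the equilibria, and a subsequence converges to a finite concatenation of solutions of (2.1).

The limit is optimal because the action is lower semicontinuous and $V$ is upper semicontinuous in $b$. The other assertions hold because minimizers have no corners. ∎

**Generating functions.** Let $A=Db(\sigma)$, and let $P$ be the projection on its unstable space $E^u$ along its stable space $E^s$. The stable subspace of the linearization of (2.1) is given by

$$p\in\operatorname{Ran}P^\top,\qquad Px=-2\int_0^\infty e^{-At}Pe^{-A^\top t}p\,dt .$$

It is a graph over $x$. Hence the local stable manifold of $(\sigma,0)$ is a smooth graph $p=-\nabla S_\sigma(x)$. Likewise the local unstable manifold is a graph $p=\nabla U_\sigma(x)$. Their orbits are the *incoming* and *outgoing characteristics*. We normalize $S_\sigma(x)$ and $U_\sigma(x)$ to be the actions of the half-orbits joining $x$ and $\sigma$. They satisfy

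$$b\cdot\nabla S_\sigma=|\nabla S_\sigma|^2,\qquad -b\cdot\nabla U_\sigma=|\nabla U_\sigma|^2 .$$

Let $\phi$ be an optimal uphill piece from $\sigma$ to $\sigma'$. It is embedded, since $V(\sigma,\cdot)$ increases strictly along it. By Jacobi's necessary condition it has no focal points. So $U_\sigma$ and $S_{\sigma'}$ extend along characteristics to a neighborhood of $\phi(\mathbb R)$.

There $U_\sigma+S_{\sigma'}\ge V(\sigma,\sigma')$, with equality on $\phi$. We call $\phi$ *nondegenerate* if the Hessian of this sum has rank $d-1$ on $\phi$. This says that the two invariant manifolds are transversal in the energy level, so it suffices to check it at one point.

**Weak coefficients.** Suppose that the eigenvalues of $A$ satisfy (G2) below. Along an incoming characteristic $(\phi,p)$, variation of constants gives

$$p_t=e^{-A^\top t}\xi+o(e^{-\lambda t}).$$

Along an outgoing characteristic $(\varphi,q)$, provided $q\equiv0$ or $\lambda<\kappa$, it gives

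$$\varphi_{-t}-\sigma=e^{-At}\eta+o(e^{-\lambda t}).$$

Here $\xi$ and $\eta$ lie in the real eigenspaces (lines or planes) of $A^\top$ and $A$ associated with the real part $\lambda$. As functions of the base point they are $C^1$, with surjective differential at $\sigma$. On $\mathcal W^u(\sigma)$ the zero set of $\eta$ is the strong unstable manifold.

Reversing time replaces $b$ by $-b$ and preserves the action. It yields coefficients $\xi^-$ and $\eta^-$, attached respectively to outgoing and incoming characteristics.

### 4.2. Generic drifts

A pair of equilibria is *primitive* if $V(\sigma,\sigma')>0$ and $\mathcal K(\sigma,\sigma')$ contains no third equilibrium. Let $\mathfrak X_*$ be the set of $b\in\mathfrak X$ satisfying the following.

- **(G1)** The set of triples of equilibria with $\sigma''\in\mathcal K(\sigma,\sigma')$ is the same for all drifts near $b$.
- **(G2)** At each equilibrium the eigenvalues are simple. Two of them have real parts of equal absolute value only if they are conjugate.
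- **(G3)** Each strong unstable manifold is transversal to the stable manifolds of the other equilibria. The same holds for $-b$.
- **(G4)** Each primitive pair is joined by a unique optimal piece. It is nondegenerate, and its weak coefficients at both ends, whenever defined, are nonzero.

*Proof of Theorem 2.1.* Strict triangle inequalities persist by Lemma 4.1. In any open set of drifts, one with the fewest equalities satisfies (G1). So (G1) is open and dense, and so is (G2). Condition (G3) is residual by the Kupka–Smale argument [21], which applies unchanged to strong unstable manifolds.

We now use time changes. The function $V$ is also the infimum of $\frac12\int(|b||\dot\psi|-b\cdot\dot\psi)\,dt$; see [9]. This functional does not depend on the parametrization and equals the action on pieces. Replacing $b$ by $cb$, for a function $c>0$, multiplies its integrand by $c$.

*Condition (G4) is open and dense among drifts satisfying (G1) and (G2).* Fix a primitive pair. Optimal pieces of nearby drifts converge to unbroken ones by Lemma 4.1, so openness follows from transversality.

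For density, choose an optimal piece $\phi$. Take a smooth $f\ge0$ which vanishes exactly on the closure of $\phi$ and is at least $\operatorname{dist}(\cdot,\phi)^2$ near one point of $\phi$. For the drift $(1+sf)b$, $s>0$, the piece $\phi$ is the only optimal one. The characteristics through a nearby point $x$ form a curve from $\sigma$ to $\sigma'$. Its old action is at least $V(\sigma,\sigma')$, and the time change adds at least $c\operatorname{dist}(x,\phi)^2$. So $\phi$ is nondegenerate.

Next take a section $\Sigma$ transversal to $\phi$ near $\sigma'$. Consider time changes $1+\sum_{j<d}a_jf_j$ supported near an earlier point of $\phi$. On $\Sigma$ they leave $S_{\sigma'}$ unchanged, while $\partial_{a_j}U_\sigma(x)=\int f_j|p|^2dt$, taken along the characteristic ending at $x$. Choose the $f_j$ so that these derivatives are coordinates on $\Sigma$.

By the implicit function theorem, the point where the optimal piece crosses $\Sigma$ then sweeps an open set. It can therefore avoid the zero sets of the weak coefficients. The other end is treated by time reversal. Thus $\mathfrak X_*$ is residual.

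*Uniqueness of the uphill pieces.* Let an uphill piece $\phi$, from $\sigma_-$ to $\sigma_+$, belong to an optimal chain from $\sigma$ to $\sigma'$. We claim that every equilibrium $\sigma''\in\mathcal K(\sigma,\sigma')$ lies in $\mathcal K(\sigma,\sigma_-)$ or in $\mathcal K(\sigma_+,\sigma')$.

Slow the drift slightly in a small ball around a point $x$ of $\phi$. Then $V(\sigma,\sigma')$ decreases. By (G1), so does $V(\sigma,\sigma'')$ or $V(\sigma'',\sigma')$, however small the ball. Hence $x$ lies on an optimal chain through $\sigma''$. This chain contains $\phi$ by Lemma 4.1, which proves the claim.

Taking $(\sigma,\sigma')=(\sigma_-,\sigma_+)$ shows that this pair is primitive. Now let $(\sigma,\sigma')=(m,m')$. By the claim, no equilibrium of $\mathcal K(m,m')$ has its value of $V(m,\cdot)$ strictly between the values at $\sigma_-$ and $\sigma_+$. Those with the same value as $\sigma_-$ are $\succeq\sigma_-$, and those with the same value as $\sigma_+$ are $\preceq\sigma_+$. So the endpoints of the uphill pieces do not depend on the chain, and (G4) concludes the proof. ∎

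Thus $\mathcal K(m,m')$ consists of $m$, the pieces $\phi_i$, and the downhill sets

$$\mathcal Z_i=\overline{\mathcal W^u(\sigma_i)}\cap\overline{\mathcal W^s(\sigma_i')} .$$

## 5. Analysis of the passage near an equilibrium

### 5.1. A boundary value problem

Place an unstable equilibrium $\sigma$ at $0$ and use norms adapted to $A$. Let $\bar b$ be a field on $\mathbb R^d$, equal to $b$ near $0$, with $D\bar b-A$ uniformly small and $D^2\bar b$ bounded. Let $\nu=\frac18\min\{\lambda,\kappa\}$. Below $r$ is small, and constants $C$ do not depend on it.

The *data* are an incoming characteristic $(\phi,p)_{t\ge0}$, an outgoing one $(\varphi,q)_{t\le0}$, both of size $O(r)$, and a *flat disc*

$$D=\{\phi_0+z+\mathsf d(z):z\in E^u\},\qquad \mathsf d\in C^1(E^u;E^s),\quad \mathsf d(0)=0,\quad \|\nabla\mathsf d\|\le1 .$$

For a *downhill entrance* we require $p\equiv0$. For an *uphill entrance* we allow any $p$ and require $\mathsf d=0$. For a *downhill exit* we require $q\equiv0$, and for an *uphill exit* we allow any $q$. Set

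$$\mu=\lambda\ \ (\text{up, then down}),\qquad \mu=\kappa\ \ (\text{down, then up}),\qquad \mu=\min\{\lambda,\kappa\}\ \ (\text{up, then up}).$$

Let $\vartheta_t=p_t+q_{t-T}$. For a continuous function $w$ and a vector $e\in E^u$, consider on $[0,T]$

$$d\psi=(\bar b(\psi)+2\vartheta_t)\,dt+dw,\qquad\psi_0\in D,\qquad P\psi_T=P\varphi_0+e. \tag{5.1}$$

Define the *interaction* $\mathcal I$ by

$$\int_0^T|\vartheta|^2dt+\int_0^T\vartheta\cdot dw=S_\sigma(\phi_0)+U_\sigma(\varphi_0)-p_0\cdot(\psi_0-\phi_0)+q_0\cdot(\psi_T-\varphi_0)+\mathcal I. \tag{5.2}$$

Let $\omega_j$ be the oscillation of $w$ on $[j,j+1]\cap[0,T]$, and put

$$n_t=|e|\,e^{-\nu(T-t)}+\sum_je^{-\nu|t-j|}\omega_j,\qquad Z=|e|^2+\sum_j\big(e^{-\nu j}+e^{-\nu(T-j)}\big)\omega_j^2 .$$

**Lemma 5.1.** *Problem (5.1) has a unique solution. Let $\psi^0,\mathcal I^0$ correspond to $w=0$, $e=0$. The following hold, locally uniformly in the data and in $b$.*

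*(1) $|\psi_t-\psi_t^0|\le Cn_t$, $\;|\psi_t^0-\phi_t|\le Cre^{-\nu(T-t)}$ and $|\psi_t^0-\varphi_{t-T}|\le Cre^{-\nu t}$. The rate $\nu$ improves to $3\mu/4$ in the second bound for an uphill entrance, and in the third for an uphill exit.*

*(2) For fixed $w$, the map $z\mapsto P\psi_T$ is a diffeomorphism of $E^u$. Its Jacobian satisfies $|\log\mathcal J-\Lambda T|\le C+C\int_0^Tn_t\,dt$. As $T\to\infty$ and $\int_0^Tn_t\,dt\to0$, the ratio $\mathcal Je^{-\Lambda T}$ converges to a positive continuous function of the data. If $q\equiv0$, the image of $D$ converges locally in $C^1$ to $\mathcal W^u(\sigma)$.*

*(3) If the entrance or the exit is uphill, then $|\mathcal I-\mathcal I^0|\le Cr(e^{-3\mu T/2}+Z)$. If $\mu=\lambda$, then*

$$\mathcal I^0=\xi\cdot e^{-AT}\eta+o(e^{-\mu T}).$$

*If $\mu=\kappa$, the same holds with $-A,\xi^-,\eta^-$.*

*(4) Let $w=\sqrt{2\epsilon}B$, $e=\sqrt\epsilon\,y$, $T=\mu^{-1}\log(1/\epsilon)+s$, and let the data converge. Build $B$ from two independent Brownian motions run from the two ends of $[0,T]$. Then $(\mathcal I-\mathcal I^0)/\epsilon$ converges in probability. So do $(\psi_0-\phi_0)/\sqrt\epsilon$ for an uphill entrance and $(\psi_T-\varphi_0)/\sqrt\epsilon$ for an uphill exit. The last two limits are Gaussian, with mean linear in $y$.*

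*Proof.* (1) Let $\Gamma(t)=e^{At}(1-P)$ for $t>0$ and $\Gamma(t)=-e^{At}P$ for $t<0$. The difference $Y$ of two forced solutions satisfies

$$Y_t=e^{At}(1-P)Y_0+e^{A(t-T)}PY_T+\int_0^T\Gamma(t-s)\,(E_sY_s\,ds+dF_s).$$

Here $F$ is the difference of the forcings, and $E_s$ is an average of $D\bar b-A$, hence small. The disc condition makes $(1-P)Y_0$ a Lipschitz function of $PY_0$, which is given by the same formula. The resulting map is a contraction in the supremum norm, so the solution exists and is unique.

Convolution with $|\Gamma|$ multiplies each of the weights in (1) by at most a constant. Since $|p_t|\le Cre^{-\lambda t}$ and $|q_{-t}|\le Cre^{-\kappa t}$, the three bounds follow.

(2) The map is bijective by (1). The slope $M_t$ of the transported disc solves a Riccati equation which preserves $\|M\|\le1$ and forgets its initial value exponentially fast. By Liouville's formula, $\frac d{dt}\log\mathcal J-\Lambda$ is a continuous function of $(\psi_t,M_t)$ bounded by $C|\psi_t|$. Now use (1), with dominated convergence at both ends of the interval.

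(3) Put $Y=\psi-\phi$ and $R_t=\bar b(\psi_t)-b(\phi_t)-Db(\phi_t)Y_t$. Define $Y',R'$ in the same way from $\varphi_{t-T}$. By (2.1),

$$d(p\cdot Y)=p\cdot(R+2q_{t-T})\,dt+p\cdot dw,$$

and similarly for $q\cdot Y'$. Hence

$$\mathcal I=p_T\cdot Y_T-q_{-T}\cdot Y_0'-\int_0^T\big(p_t\cdot R_t+q_{t-T}\cdot R_t'+2p_t\cdot q_{t-T}\big)dt-S_\sigma(\phi_T)-U_\sigma(\varphi_{-T}). \tag{5.3}$$

For an uphill entrance, (1) gives $|R_t-R_t^0|\le Cn_t(n_t+e^{-3\mu(T-t)/4})$. So the $p$-terms of $\mathcal I-\mathcal I^0$ are at most

$$Cr\Big(e^{-\mu T}n_T+\int_0^Te^{-\mu t}n_t^2\,dt+e^{-3\mu T/4}\int_0^Te^{-\mu t/4}n_t\,dt\Big)\le Cr(e^{-3\mu T/2}+Z). \tag{5.4}$$

The $q$-terms are symmetric.

Let $\mu=\lambda$, $w=0$ and $e=0$. The terms of (5.3) involving $Y'$, $R'$, $S_\sigma$ or $U_\sigma$ are $o(e^{-\lambda T})$. For fixed $s$ we have $Y_{T-s}\to\varphi_{-s}$, and $|R_{T-s}|\le Ce^{-3\lambda s/2}$. Let $P_1$ be the spectral projection on the eigenspace containing $\eta$. Dominated convergence gives

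$$\mathcal I^0=\xi\cdot e^{-AT}\Big[P_1\varphi_0-\int_0^\infty e^{As}P_1\big(b(\varphi_{-s})-A\varphi_{-s}+2q_{-s}\big)ds\Big]+o(e^{-\lambda T}).$$

The bracket equals $\lim_{s\to\infty}e^{As}P_1\varphi_{-s}=\eta$. The case $\mu=\kappa$ is symmetric.

(4) For an uphill entrance and fixed $t$, we have $\psi_t^0-\phi_t=O(\epsilon^{3/4})$. Pass to the limit in the integral equation. Then $Y/\sqrt\epsilon$ converges locally to the unique solution, of subexponential growth, of

$$dG=Db(\phi)G\,dt+\sqrt2\,dB,\qquad G_0\in E^u .$$

The first and third terms on the left of (5.4) are $o(\epsilon)$, and the second controls the tail of the integral. So the $p$-terms of $(\mathcal I-\mathcal I^0)/\epsilon$ converge to $-\frac12\int_0^\infty p\cdot D^2b(\phi)(G,G)\,dt$. The exit is symmetric. ∎

### 5.2. The sign of the interaction

**Lemma 5.2.** *Let $b\in\mathfrak X_*$. Let two consecutive pieces of an optimal chain, not both downhill, meet at an unstable equilibrium $\sigma$. For the corresponding data, $e^{\mu T}\mathcal I^0$ converges to a strictly positive limit.*

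*Proof.* By time reversal assume $\mu=\lambda$, so the entrance is uphill. Let the incoming piece start at $\sigma_-$. Suppose that $\xi\cdot e^{-AT}\eta\le-ce^{-\lambda T}$ along a sequence $T\to\infty$. We construct a cheaper path.

Reach $\psi_0^0$ from $\sigma_-$ along a characteristic. This costs

$$U_{\sigma_-}(\phi_0)+p_0\cdot(\psi_0^0-\phi_0)+O(e^{-3\mu T/2}).$$

Then follow $\psi^0$, whose action is given by (5.2).

If the exit is uphill towards $\sigma_+$, finish along a characteristic, at the cost

$$S_{\sigma_+}(\varphi_0)-q_0\cdot(\psi_T^0-\varphi_0)+O(e^{-3\mu T/2}).$$

If the exit is downhill towards $\sigma_+$, move $\varphi_0$ by $o(1)$ in $\mathcal W^u(\sigma)$ so that $\psi_T^0\in\mathcal W^s(\sigma_+)$. This is possible by Lemma 5.1(2) and transversality.

In both cases the total cost is $V(\sigma_-,\sigma)+V(\sigma,\sigma_+)+\mathcal I^0+o(e^{-\mu T})$. This contradicts optimality.

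We have $\xi\ne0$ by (G4). If also $\eta\ne0$, the weakest unstable eigenvalue must be real, since otherwise the expression oscillates. Then $\xi\cdot\eta>0$.

For an uphill exit, $\eta\ne0$ by (G4). For a downhill exit, the argument applies to every orbit in $\mathcal W^u(\sigma)\cap\mathcal W^s(\sigma_+)$. By (G3), the restriction of $\eta$ to this manifold is a submersion at its zeros. A zero would therefore produce a nearby orbit violating the previous paragraph. ∎

## 6. Analysis of hitting probabilities

Fix $b\in\mathfrak X_*$ and a direct pair $(m,m')$. Let

$$h(x)=\mathbb P_x[X_{\tau_{\mathcal E}}\in\mathcal E(m')],\qquad S=V(\cdot,m'),\qquad\mathcal K=\mathcal K(m,m').$$

The valleys are so small that $\mathcal K$ avoids those of third sinks, and meets $\mathcal E(m)$ only along an initial part of $\phi_1$. Put $\beta_i=\frac12+\gamma_i+\dots+\gamma_n$, with $\beta_{n+1}=\frac12$. Near $\phi_i$ define

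$$g_\epsilon^i=\epsilon^{-\beta_i}\,h\,e^{(S_{\sigma_i}+S(\sigma_i))/\epsilon}.$$

**Proposition 6.1.** *For each $i$ the following holds.*

**(U$_i$)** *If $\phi_i([t,\infty))$ avoids the valleys, there is $a_i(t)\in(0,\infty)$ such that $g_\epsilon^i(x_\epsilon)\to a_i(t)$ for every sequence $x_\epsilon\to\phi_i(t)$.*

The proof is a backward induction on $i$. When $\sigma_i\ne\sigma_i'$ it passes through a second statement. Put

$$\beta_i'=\beta_{i+1}+\frac{\Lambda(\sigma_i')}{\kappa(\sigma_i')}+\frac{k(\sigma_i')-1}2,\qquad\tilde h=\epsilon^{-\beta_i'}e^{S(\sigma_i)/\epsilon}h .$$

Call a $C^1$ map $\iota$, defined on an open subset of a Euclidean space, *admissible* if it takes values in $\overline{\mathcal W^u(\sigma_i)}\setminus\{\sigma_i,\sigma_i'\}$ and is transversal to all stable manifolds.

**(D$_i$)** *For each admissible $\iota$ there is a locally finite measure to which $\tilde h(\iota_\epsilon(s))\,ds$ converges vaguely, whenever $\iota_\epsilon\to\iota$ in $C^1$. It is carried by $\iota^{-1}(\mathcal Z_i)$ and charges every open set meeting $\iota^{-1}(\mathcal W^s(\sigma_i'))$.*

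Both statements concern all sequences, so they contain uniform bounds. For small $\epsilon$, the function $g^i_\epsilon$ is bounded near compact arcs of $\phi_i$. Likewise, the integrals of $\tilde h$ over a compact set of parameters are bounded on a $C^1$-neighborhood of $\iota$.

### 6.1. Consequences of Freidlin–Wentzell theory

Every point can be joined to a valley at zero cost. The estimates of [7, Ch. 6, §§1–3, 5] therefore give, for $\delta>0$, closed $K$, small $\epsilon$ and all $x$,

$$\mathbb E_x[\tau_{\mathcal E}]\le e^{\delta/\epsilon},\qquad\mathbb P_x[\tau_K\le\tau_{\mathcal E}]\le e^{-(V(x,K)-\delta)/\epsilon}. \tag{6.1}$$

In particular $h\le e^{-(S-\delta)/\epsilon}$. Covering the torus by small balls, we also get, for continuous $F$,

$$\mathbb E_x\int_0^{\tau_{\mathcal E}}e^{-F(X_t)/\epsilon}dt\le\exp\Big\{-\frac1\epsilon\Big(\min_y\,[V(x,y)+F(y)]-\delta\Big)\Big\}. \tag{6.2}$$

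The same bound holds for the sum over integer times.

Let $x_0\in\mathcal K$. A path $\psi$ on $[0,l]$ is *optimal after $x_0$* if

$$V(x_0,\psi_0)+I(\psi)+S(\psi_l)=S(x_0). \tag{6.3}$$

Given $L,\varsigma>0$, call a trajectory *deviant* if, before $\tau_{\mathcal E}$, it has a segment of duration at most $L$ at uniform distance at least $\varsigma$ from all such paths.

**Lemma 6.2.** *There are $c>0$ and a neighborhood of $x_0$ on which*

$$\mathbb P_x[\text{deviant},\ X_{\tau_{\mathcal E}}\in\mathcal E(m')]\le e^{-(S(x_0)+c)/\epsilon}.$$

*Proof.* After increasing $L$ by one, we may let the segment start at an integer time. By lower semicontinuity, the left side of (6.3) is at least $S(x_0)+2c$ on such segments. Sum over the starting time using (6.2). Bound the segment by the finite-time large deviation principle, and the rest of the trajectory by the bound on $h$. Continuity of $V$ allows us to move the starting point. ∎

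### 6.2. Representation of a passage

Place an unstable equilibrium $\sigma\in\mathcal K$ at $0$. Let $x_0\in\mathcal K$ be a point whose piece ends at $\sigma$ and remains in the ball of radius $r/4$. We allow $x_0=\sigma$ when the entrance and the exit are both downhill.

Take a continuous cutoff $\chi$ with values in $[0,1]$, equal to $1$ for $|x|\le r/2$ and to $0$ for $|x|\ge r$. Define

$$\mathfrak w_T=(1-\chi(X_T))\prod_{1\le j\le T}\chi(X_{T-j}).$$

The sum of $\mathfrak w_{s+j}$ over $j\ge0$ telescopes to one for each $s\in[0,1)$. Hence $\int_0^\infty\mathfrak w_T\,dT=1$.

Let $\mathcal G_T$ be the event that:

1. $T\ge T_0$ and $|X_t|\le Cr$ on $[0,T]$;
2. $X_T$ is within $\varsigma$ of the pieces of $\mathcal K$ issued from $\sigma$;
3. if these pieces are downhill, $X_t-\int_0^tb(X_s)ds$ oscillates by at most $\varsigma$ on $[T-T_0,T]$.

Fix $T_0$ and $\varsigma$. A trajectory which starts near $x_0$ and has $\mathfrak w_T>0$ satisfies $\mathcal G_T$, unless it is deviant for suitable parameters. By Lemma 6.2 and the Markov property, for $x$ near $x_0$,

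$$h(x)=\int_{T_0}^\infty\mathbb E_x\big[\mathfrak w_T\mathbf 1_{\mathcal G_T}h(X_T)\big]\,dT+O(e^{-(S(x_0)+c)/\epsilon}). \tag{6.4}$$

Let flat discs $D_\epsilon$, through points $\phi_0=\phi_0^\epsilon\to x_0$, converge in $C^1$. We study

$$N_\epsilon=e^{S(\sigma)/\epsilon}\int_{D_\epsilon}f_\epsilon(x)\,h(x)\,e^{[S_\sigma(\phi_0)-p_0\cdot(x-\phi_0)]/\epsilon}\,dz .$$

For an uphill entrance, $f_\epsilon(x)=f((x-\phi_0)/\sqrt\epsilon)$ with $f\in C_c(E^u)$. For a downhill entrance, $\phi_0\in\mathcal W^s(\sigma)$ and $f_\epsilon\to f$ uniformly, with supports near $x_0$. The error in (6.4) contributes an exponentially small amount to $N_\epsilon$.

For fixed $T$, add the drift $2\vartheta_t$ by Girsanov's theorem. The trajectory then solves the equation in (5.1) with $w=\sqrt{2\epsilon}B$. The density is $e^{-\mathcal A/\epsilon}$, where $\mathcal A$ is the left side of (5.2). The added drift does not depend on the initial point in $D_\epsilon$. So, for each fixed $w$, we can change variables from $z$ to $P\psi_T$.

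We choose $r$ so small that, for bounded $e/\sqrt\epsilon$,

$$\mathbb E\Big[\Big(e^{\Lambda T}\mathcal J^{-1}e^{CrZ/\epsilon}\Big)^2\Big]\le C'e^{C'\sqrt\epsilon\,T}. \tag{6.5}$$

This is possible by Lemma 5.1(2), because the variables $\omega_j/\sqrt\epsilon$ are independent with Gaussian tails.

**Lemma 6.3 (uphill exit).** *Let $\sigma=\sigma_i'$ with $i<n$, and assume (U$_{i+1}$). Then*

$$\epsilon^{-\beta_{i+1}-\Lambda/\mu-(k-1)/2}N_\epsilon$$

*converges to the integral of $f$ against a nonzero finite measure, which depends only on the limiting data. For a downhill entrance this measure is a multiple of $\delta_{x_0}$.*

*Proof.* Let $\Theta\ge0$ be continuous with integral one, positive on the open unit ball and zero outside it. In (6.4) insert

$$1=\epsilon^{-d/2}\int\Theta\big((X_T-y_0)/\sqrt\epsilon\big)\,dy_0 .$$

Only points $y_0$ near a compact arc of $\phi_{i+1}$ contribute. For each $y_0$, let $(\varphi,q)$ be the outgoing characteristic ending at $y_0$, and write $\psi_T=y_0+\sqrt\epsilon\,z'$. On the support of $\Theta$,

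$$U_\sigma(y_0)+q_0\cdot(\psi_T-y_0)=U_\sigma(\psi_T)-\tfrac\epsilon2D^2U_\sigma(y_0)(z',z')+o(\epsilon).$$

Let $F=U_\sigma+S_{\sigma_{i+1}}-V(\sigma,\sigma_{i+1})$. Up to a negligible error, (5.2) gives

$$N_\epsilon=\epsilon^{\beta_{i+1}-d/2}\iiint\mathbb E\Big[\mathcal J^{-1}f_\epsilon(\psi_0)\,\mathfrak w_T\mathbf 1_{\mathcal G_T}\,\Theta(z')\,g_\epsilon^{i+1}(\psi_T)\,e^{\frac12D^2U_\sigma(z',z')+o(1)}\,e^{-(F(\psi_T)+\mathcal I)/\epsilon}\Big]\,de\,dy_0\,dT .$$

Substitute

$$y_0=\phi_{i+1}(t)+\sqrt\epsilon\,u\quad(u\perp\dot\phi_{i+1}(t)),\qquad e=\sqrt\epsilon\,y,\qquad T=\mu^{-1}\log(1/\epsilon)+s .$$

Together with $\mathcal J^{-1}$, this produces the factor $\epsilon^{(d-1)/2+k/2+\Lambda/\mu}$. The variables $t$ and $y$ stay bounded.

By nondegeneracy, $F(\psi_T)/\epsilon\ge c|u|^2-C$. By Lemmas 5.1(3) and 5.2, for $T_0$ large and $\varsigma$ small,

$$\mathcal I\ge ce^{-\mu T}-CrZ\qquad\text{on }\mathcal G_T. \tag{6.6}$$

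In view of (6.5), the rescaled integrand has $L^2(\mathbb P)$ norm at most

$$C\exp\{-c|u|^2-ce^{-\mu s}-\Lambda s+\Lambda|s|/2\},$$

which is integrable.

For fixed $(t,u,y,s)$, every factor converges in probability by Lemma 5.1 and (U$_{i+1}$). In particular $\mathbf 1_{\mathcal G_T}\to1$ where the weight is positive, and

$$\mathfrak w_T\to(1-\chi(\varphi_0))\prod_{j\ge1}\chi(\varphi_{-j}).$$

This last limit is positive at some point of every outgoing orbit. A Gaussian vector charges every neighborhood of its mean, so the limit of $\Theta(z')$ is not almost surely zero for small $y$. Finally $\psi_0\to x_0$. Dominated convergence concludes the proof. ∎

For a downhill exit we add only the drift $2p_t$. We take $e=0$ and let $\varphi_0$ be the point of the local unstable manifold above $y=P\psi_T$. Up to a negligible error,

$$N_\epsilon=\epsilon^{\beta_i'}\int_{T_0}^\infty\mathbb E\int_{E^u}\mathcal J^{-1}f_\epsilon(\psi_0)\,\mathfrak w_T\mathbf 1_{\mathcal G_T}\,e^{-\mathcal I/\epsilon}\,\tilde h(\psi_T(y))\,dy\,dT. \tag{6.7}$$

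Suppose the weight in (6.7) is positive for some $y$. At time $T-T_0$ the image of $D_\epsilon$ is then a flat disc passing through the ball of radius $Cr$, and afterwards the forcing is small. By the inclination lemma, for $T_0$ large and then $\varsigma$ small:

$(*)$ the disc $y\mapsto\psi_T(y)$ lies in any prescribed $C^1$-neighborhood of a fixed compact annulus of $\mathcal W^u(\sigma)\setminus\{\sigma\}$, over the relevant values of $y$.

**Lemma 6.4 (downhill exit).** *Let $\sigma=\sigma_i\ne\sigma_i'$, with the entrance along $\phi_i$, and assume (D$_i$). Then $\epsilon^{-\beta_i'-\Lambda/\lambda}N_\epsilon$ converges to the integral of $f$ against a nonzero finite measure, which depends only on $x_0$.*

*Proof.* The annulus is admissible. By $(*)$ and (D$_i$), the integral of $\tilde h(\psi_T(y))$ in (6.7) is bounded. Lemma 5.2 applies to all points of the annulus in $\mathcal Z_i$, and these form a compact set. So (6.6) holds again.

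Put $T=\lambda^{-1}\log(1/\epsilon)+s$. The integrand is dominated as before. For fixed $s$, the disc converges in $C^1$ to the annulus. The factors other than $\tilde h$ and the indicator converge uniformly in $y$, in probability, after removing $\epsilon^{\Lambda/\lambda}$. The indicator tends to one near $\mathcal Z_i$, which carries the limit measure of (D$_i$). Hence the integral converges.

The limit is nonzero because $\mathcal W^u(\sigma_i)$ meets $\mathcal W^s(\sigma_i')$. ∎

### 6.3. Propagation along downhill sets

**Lemma 6.5.** *Statement (D$_n$) holds. If $i<n$ and $\sigma_i\ne\sigma_i'$, then (U$_{i+1}$) implies (D$_i$).*

*Proof.* For $i=n$ we have $\tilde h=h\le1$. Moreover $h\to\mathbf 1_{\mathcal D(m')}$ locally uniformly on the union of the basins. By transversality, the preimage of this union has full measure. This proves (D$_n$).

Let $i<n$. The statement is local in the parameter, so consider $x_0=\iota(s_0)$. If $x_0\notin\mathcal Z_i$, then $S(x_0)>S(\sigma_i)$, and $\tilde h$ is exponentially small near $x_0$. Otherwise $x_0\in\mathcal W^s(\sigma)$ for some $\sigma\succeq\sigma_i'$. We argue by induction on $\sigma$ for the order $\succeq$, and first make two reductions.

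Foliate the parameter set near $s_0$ by $k(\sigma)$-dimensional slices transversal to $\mathcal W^s(\sigma)$. They are admissible. By Fubini's theorem and the uniform bounds, it suffices to treat one slice near its intersection with $\mathcal W^s(\sigma)$. Its other points lie off $\mathcal Z_i$ or converge to lower equilibria.

Next fix $L$, and let $X_L^x$ be the stochastic flow. By Lemma 6.2, near $x_0$,

$$\tilde h(x)=\mathbb E\Big[\tilde h(X_L^x);\ \sup_{t\le L}|\sqrt{2\epsilon}B_t|\le\varsigma\Big]+o(1).$$

On this event $X_L\circ\iota_\epsilon$ is $C^1$-close to $\Phi_L\circ\iota$, and it converges to it. So the statement for $\Phi_L\circ\iota$ implies the statement for $\iota$. For large $L$, the image is part of a flat disc near $\sigma$.

If $\sigma=\sigma_i'$, apply Lemma 6.3 with a downhill entrance. Its exponent is exactly $\beta_i'$, and its limit is a positive mass at $x_0$.

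If $\sigma\ne\sigma_i'$, use (6.7) with $p=q=0$ and $\mathcal I=0$. Condition 2 in $\mathcal G_T$ is not needed here and is dropped. The points of the annulus in $(*)$, and all nearby points, converge to equilibria below $\sigma$. By the induction hypothesis, $(*)$ and (6.5), the integrand in $T$ is at most $Ce^{-\Lambda T/2}$.

For fixed $T$, the disc converges to the image under $\Phi_T$ of the limit disc, which is admissible. The induction hypothesis and dominated convergence complete the proof. ∎

### 6.4. Proof of Proposition 6.1

If $\sigma_i=\sigma_i'$, apply Lemma 6.3. Otherwise apply Lemmas 6.5 and 6.4. By (2.2), in both cases the exponent obtained is $\beta_i+k(\sigma_i)/2$.

Take $x_0=\phi_i(t_0)$ with $t_0$ large, and $x_\epsilon\to x_0$. Expand $S_{\sigma_i}$ to second order at $x_\epsilon$. We find that the measures $g_\epsilon^i(x_\epsilon+\sqrt\epsilon z)\,dz$ on $E^u$ converge vaguely to a nonzero measure which does not depend on the sequence. In particular they are locally bounded, uniformly over centers near $x_0$.

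Let $v=b-2\nabla S_{\sigma_i}$. The function $g=g_\epsilon^i$ solves

$$\epsilon\Delta g+v\cdot\nabla g-(\Delta S_{\sigma_i})\,g=0. \tag{6.8}$$

Let $x_\epsilon(t)$ be the orbit of $v$ from $x_\epsilon$. Then $g(x_\epsilon(t)+\sqrt\epsilon z)$, $z\in\mathbb R^d$, solves a backward, uniformly parabolic equation in $(t,z)$. Its coefficients are locally bounded, with their derivatives, uniformly in $\epsilon$.

This function is nonnegative. Integrating the previous bound over the stable directions shows that it is bounded in $L^1_{\rm loc}$ for small $t\ge0$. Interior estimates give equicontinuity at $t=0$.

Hence $g(x_\epsilon+\sqrt\epsilon z)$ converges locally uniformly on $E^u$, to a nonzero limit independent of the sequence. Replacing $x_\epsilon$ by $x_\epsilon+\sqrt\epsilon z$ shows that this limit is a constant $a_i(t_0)>0$.

For $t<t_0$, apply the Feynman–Kac formula to (6.8), over the time $t_0-t$, in a thin tube moving with $\phi_i$. By Lemma 6.2, trajectories which leave the tube contribute $o(1)$. The diffusion with drift $v$ converges to $\phi_i$. So (U$_i$) holds with

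$$a_i(t)=a_i(t_0)\exp\Big\{-\int_t^{t_0}\Delta S_{\sigma_i}(\phi_i(s))\,ds\Big\}.\qquad∎$$

## 7. Analysis of the resolvent equation

### 7.1. A test function

We use a theorem of Sheu [22] and Mikami [20], in the form given in [17, Theorem 2]. Let a smooth drift on $\mathbb R^d$ have the form $-\nabla F-\ell$, with $\ell\cdot\nabla F=0$. Assume that:

- $F\ge0$ has a single critical point, which is a nondegenerate zero;
- $|\nabla F|$ is bounded away from zero at infinity;
- the derivatives of $F$ of order at least two, and of $\ell$ of order at least one, are bounded.

Then the invariant density $\rho_\epsilon$ satisfies $\epsilon^{d/2}e^{F/\epsilon}\rho_\epsilon\to a_0$ in $C^1_{\rm loc}$, with $a_0>0$.

Near a sink $m$, the function $U_m$ is strictly convex and equals $V(m,\cdot)$. Extend it to a strictly convex function $F$ which is quadratic at infinity, and cut off $\ell=-b-\nabla U_m$. This gives a drift as above which equals $b$ near $m$.

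Let $2c_0=\min_{m\ne m'}V(m,m')$, and fix $\delta\ll\delta_0\ll c_0$. Let $\chi_m$ be a smooth decreasing function of $U_m$, equal to $1$ for $U_m\le\delta_0$ and to $0$ for $U_m\ge2\delta_0$. Then

$$f_\epsilon:=\mathscr L_\epsilon^*(\chi_m\rho_\epsilon)=\epsilon^{-d/2}e^{-U_m/\epsilon}\big[-a_0\,(b+2\nabla U_m)\cdot\nabla\chi_m+o(1)\big]. \tag{7.1}$$

This function is supported in the shell $\delta_0\le U_m\le2\delta_0$, and its leading term is nonnegative. Also $\int f_\epsilon=0$, $\int|f_\epsilon|\le e^{-\delta_0/2\epsilon}$ and $\int\chi_m\rho_\epsilon\to1$.

Choose a Euclidean norm in which the flow contracts near $m$. Let $\mathcal E(m)$ be a ball for this norm, so small that $U_m\le\delta$ on the ball $\mathcal E'$ of three times its radius.

For $m'\ne m$ let $h_{m'}(x)=\mathbb P_x[X_{\tau_{\mathcal E}}\in\mathcal E(m')]$. Since $U_m+V(\cdot,m')\ge V(m,m')$, we always have

$$\Big|\int f_\epsilon h_{m'}\Big|\le e^{-(V(m,m')-\delta)/\epsilon}.$$

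For a direct pair, only a neighborhood of $\phi_1$ contributes to this integral. There we use (7.1), Proposition 6.1 and Laplace's method in the $d-1$ directions transversal to $\phi_1$. The resulting power of $\epsilon$ is $\beta_1-\frac12=\gamma(m,m')$. Hence, for some $c(m,m')>0$,

$$\int f_\epsilon h_{m'}\sim c(m,m')\,\epsilon^{\gamma(m,m')}e^{-V(m,m')/\epsilon}. \tag{7.2}$$

These are the constants of Theorems 2.2 and 3.1.

### 7.2. One transition

For $\theta>0$ let

$$u_{m'}(x)=\mathbb E_x\big[e^{-\tau_m/\theta};X_{\tau_m}\in\mathcal E(m')\big],\qquad u_\dagger=1-\sum_{m'\ne m}u_{m'} .$$

**Proposition 7.1.** *Uniformly in $\theta\ge e^{c_0/\epsilon}$ and on $\mathcal E(m)$,*

$$(\theta^{-1}+R_\epsilon(m))\,u_\dagger\sim\theta^{-1},\qquad(\theta^{-1}+R_\epsilon(m))\,u_{m'}\sim r_\epsilon(m,m')$$

*if $(m,m')$ is direct. Otherwise $(\theta^{-1}+R_\epsilon(m))\,u_{m'}\le e^{-(V(m,m')-c_0)/\epsilon}$.*

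*Proof.* Let $u$ be one of these functions. Put $(\mathsf s,\mathsf i)=(\theta^{-1},1)$ for $u_\dagger$, and $(\mathsf s,\mathsf i)=(e^{-V(m,m')/\epsilon},0)$ for $u_{m'}$. Then $\mathscr L_\epsilon u=(u-\mathsf i)/\theta$ outside the other valleys. Let $H=\sum_{m''\ne m}h_{m''}$ and $\mathsf R=\theta^{-1}+R_\epsilon(m)$.

By the Markov property at $\tau_{\mathcal E}$ and (6.1),

$$u-u(m)=K-u(m)H+O\big(\operatorname{osc}_{\mathcal E(m)}u+u(m)e^{\delta/\epsilon}/\theta\big). \tag{7.3}$$

For $u_\dagger$ we have $0\le K\le e^{\delta/\epsilon}/\theta$. For $u_{m'}$ we have $K=\mathbb E[e^{-\tau_{\mathcal E}/\theta};X_{\tau_{\mathcal E}}\in\mathcal E(m')]$, and (6.2) gives

$$0\le h_{m'}-K\le\theta^{-1}\,\mathbb E\int_0^{\tau_{\mathcal E}}h_{m'}(X_t)\,dt\le\theta^{-1}e^{-(V(\cdot,m')-\delta)/\epsilon}.$$

Put $\mathsf e=e^{3\delta/\epsilon}(\mathsf s+u(m)\mathsf R)$. Then (7.3) gives $\operatorname{osc}_{\mathcal E'}u\le2\operatorname{osc}_{\mathcal E(m)}u+C\mathsf e$.

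Run two copies of the diffusion from points of $\mathcal E(m)$, with the same noise, for the time $1/\epsilon$. With probability tending to one they stay in the ball of twice the radius and end within $e^{-c/\epsilon}$ of each other. On that ball, interior estimates give

$$|\nabla u|\le C\epsilon^{-1}\operatorname{osc}_{\mathcal E'}u+C\sup_{\mathcal E'}|\mathscr L_\epsilon u| .$$

Dynkin's formula therefore yields

$$\operatorname{osc}_{\mathcal E(m)}u\le o(1)\operatorname{osc}_{\mathcal E'}u+C\epsilon^{-1}\sup_{\mathcal E'}|\mathscr L_\epsilon u| .$$

Combining the two inequalities, $\operatorname{osc}_{\mathcal E'}u\le C\mathsf e$.

Now insert (7.3) in the identity $\int\chi_m\rho_\epsilon\,\mathscr L_\epsilon u=\int f_\epsilon\,(u-u(m))$. Note that $\int\chi_m\rho_\epsilon|u-u(m)|\le C\mathsf e$. We obtain

$$u(m)\Big[\frac{1+o(1)}\theta+\int f_\epsilon H\Big]=\int f_\epsilon K+\mathsf i\,\frac{1+o(1)}\theta+O(\mathsf e\,e^{-\delta_0/2\epsilon}).$$

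The minimum of $V(m,\cdot)$ over the other sinks is attained only at direct pairs. So $\int f_\epsilon H\sim R_\epsilon(m)$ by (7.2). The error term is exponentially smaller than $\mathsf s+u(m)\mathsf R$. This proves the estimates at $m$. They extend to $\mathcal E(m)$ because $e^{3\delta/\epsilon}\mathsf R$ is exponentially small. ∎

*Proof of Theorem 3.1.* Letting $\theta\to\infty$ at fixed $\epsilon$ gives the first two assertions. Taking $1/\theta=sR_\epsilon(m)$ gives the limit of the Laplace transform. ∎

### 7.3. All time scales

By (6.1), the process reaches any neighborhood of $\mathcal M_0$ in time $e^{o(1/\epsilon)}$. It then stays near the sink for an exponentially long time. Apply the Markov property at time $t-e^{\delta'/\epsilon}$, with $\delta'$ small. For every neighborhood $\mathcal O$ of $\mathcal M_0$ and every $t_\epsilon\to\infty$, we get

$$\sup_{x\in\mathcal E}\,\sup_{t\ge t_\epsilon}\mathbb P_x[X_t\notin\mathcal O]\to0. \tag{7.4}$$

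**Proposition 7.2.** *Let $\mathsf T$ be an independent exponential time of mean $\theta$. Uniformly in $\theta\ge e^{c_0/\epsilon}$ and $x\in\mathcal E(m)$, for all $m_*\in\mathcal M_0$,*

$$\mathbb P_x[X_{\mathsf T}\in\mathcal E(m_*)]-\mathbb P_m[\mathbf y^\epsilon_{\mathsf T}=m_*]\to0 .$$

*Proof.* By (7.4) it suffices to estimate the probability $v(x)$ that the last valley visited before $\mathsf T$ is $\mathcal E(m_*)$. For $x\in\mathcal E(m)$,

$$v(x)\le u_\dagger(x)\mathbf 1_{\{m=m_*\}}+\sum_{m'\ne m}u_{m'}(x)\sup_{\mathcal E(m')}v .$$

Evaluate this at a maximum point $x_m$ of $v$ in each valley. Then $v$ is bounded above by the corresponding probability for the finite chain with transition probabilities $u_{m'}(x_m)$ and $u_\dagger(x_m)$. Minimum points give a lower bound of the same kind.

By the matrix-tree theorem, each bound is a ratio of weights of spanning trees of $\mathcal M_0\cup\{\dagger\}$ directed to $\dagger$. The numerator sums over the trees in which the path from $m$ ends with the edge $m_*\to\dagger$, and the denominator over all trees. The edge weights can be taken to be the quantities in Proposition 7.1. It remains to show that trees with a non-direct edge $m\to m'$ are negligible.

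Splitting at intermediate sinks gives direct pairs $m=m_0,\dots,m_l=m'$, with $l\ge2$, whose costs add up to $V(m,m')$. For $j=l-1,\dots,0$ in turn, redirect the edge leaving $m_j$ to $m_{j+1}$ whenever the current path from $m_j$ contains $m$. The result is again a tree.

If only the edge leaving $m$ has changed, its cost has dropped by at least $2c_0$. Otherwise the new edges cost at most $V(m,m')$ in total, and a further edge of weight at most $Ce^{-2c_0/\epsilon}$ has been removed. In both cases the weight has grown by a factor at least $e^{c_0/2\epsilon}$. ∎

## 8. Proof of Theorem 2.2

A trajectory from $x\in\mathcal D(m)$ enters $\mathcal E(m)$ in bounded time with probability tending to one. By (7.4), it suffices to prove that $\mathbb P_x[X_t\in\mathcal E(m')]$ has the limits in (a) and (b), uniformly in $x\in\mathcal E(m)$. The uniform assertion then follows, because every sequence of times has a subsequence of type (b) or with $t/\theta_\epsilon^{(p)}$ converging in $(0,\infty)$. The argument below gives (a) locally uniformly in $t$.

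We argue by induction on $p$. Let $\varrho_\epsilon\succ\theta_\epsilon^{(p-1)}$. By (a) at level $p-1$ and a diagonal argument, there is $s_\epsilon$ with $\theta_\epsilon^{(p-1)}\prec s_\epsilon\prec\varrho_\epsilon$ at which the valley probabilities converge to $\Pi^{(p-1)}$. For $p=1$, any slowly growing $s_\epsilon$ will do.

For $\mathcal M\in\mathscr V^{(p)}$ let $\mathcal E(\mathcal M)$ be the union of its valleys, and put

$$\mathsf D(t)=\sup_{x\in\mathcal E(\mathcal M)}\mathbb P_x[X_t\notin\mathcal E(\mathcal M)] .$$

The Markov property gives $\mathsf D(t)\le\mathsf D(s)+\mathsf D(t-s)$. Averaging over $s$,

$$\mathsf D(t)\le\frac2t\int_0^t\mathsf D(s)\,ds\le\frac{6}{t}\int_0^\infty e^{-s/t}\,\mathsf D(s)\,ds. \tag{8.1}$$

Use the coupling of Section 7.2 and the interior estimate $|\nabla\mathbb E_x[F(X_1)]|\le C\epsilon^{-1}\|F\|_\infty$. They show that, for $s\ge2/\epsilon$, the law of $X_s$ is the same for all starting points of a valley, up to $o(1)$ in total variation. Hence

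$$\mathsf D(s)\le\sum_{m\in\mathcal M}\mathbb P_m[X_s\notin\mathcal E(\mathcal M)]+o(1),$$

and Proposition 7.2 applies to the right side of (8.1).

The finite chain started in $\mathcal M$ is still in $\mathcal M$ at times between $\theta_\epsilon^{(p-1)}$ and $a\theta_\epsilon^{(p)}$, up to an error which vanishes with $a$. We conclude that

$$\mathsf D(t)\le o_a(1)+o_\epsilon(1)\qquad\text{for }\ \theta_\epsilon^{(p-1)}\prec t\le a\,\theta_\epsilon^{(p)} .$$

For $t\le e^{c_0/\epsilon}$ this holds directly, since no transition has occurred. For $p=\mathfrak q+1$ there is no upper restriction on $t$.

Let $\varrho_\epsilon\le a\theta_\epsilon^{(p)}$, and split $[0,\varrho_\epsilon]$ at $s_\epsilon$ and $\varrho_\epsilon-s_\epsilon$. The first interval selects $\mathcal M$ with probability $\mathfrak a^{(p-1)}(m,\mathcal M)$. The second preserves $\mathcal M$, and the third produces $\pi_{\mathcal M}$. Thus

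$$\mathbb P_x[X_{\varrho_\epsilon}\in\mathcal E(m')]=\Pi^{(p-1)}(m,m')+o_a(1)+o_\epsilon(1). \tag{8.2}$$

This proves (b).

Now let $p\le\mathfrak q$. Apply the Markov property at time $(t-a)\theta_\epsilon^{(p)}$, then (7.4) and (8.2). This shows that $t\mapsto\mathbb P_x[X_{t\theta_\epsilon^{(p)}}\in\mathcal E(m')]$ is asymptotically equicontinuous on $(0,\infty)$. By Proposition 7.2, every limit point has the same Laplace transform as $t\mapsto\Pi_t^{(p)}(m,m')$. This proves (a). ∎

## 9. Proof of Theorem 3.2

**The drift.** Fix $s<0<a<a'<s+1$. Let $f$ be smooth and $1$-periodic, with exactly two zeros per period. These are simple and located at $s$ and $0$, with $f<0$ on $(s,0)$. We require

$$\int_s^0|f|=1,\qquad\int_0^af\ge1,\qquad\int_{a'}^{s+1}f\ge2 .$$

Let $g(y)=-K\sin4\pi y$, where $K\ge4\pi$ and $4\pi K>f'(0)$. Put

$$b(x,y)=c(x)\,(f(x),g(y)),$$

where $c$ is smooth and positive, equals $1$ outside $(a,a')$, and is very small at some point of $(a,a')$.

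This is a time change of a product flow, so $b\in\mathfrak X$. Its sinks are $m=(s,0)$ and $m'=(s,\frac12)$. The point $\sigma=(0,0)$ is a saddle with $\lambda<\kappa$.

**Its optimal chains.** Climb from $m$ to $\sigma$, follow the flow to the place where $c$ is small, and move vertically there. This shows that $V(m,m')<\frac32$.

Outside the strip $a<x<a'$ the two coordinates are decoupled. Crossing $y=\pm\frac14$ there costs at least $2$, and so does entering the strip through $x=a'$. Hence an optimal chain first enters the strip through $x=a$, and until then each coordinate is optimal separately.

The first coordinate climbs to $0$ and then follows its flow, which takes infinite time. So the chain stops at an equilibrium with $x=0$. This must be $\sigma$, and the first piece runs along the axis $y=0$.

The second piece is uphill, since the flow would return to $m$. It leaves $\sigma$ with $\dot x=f(x)$ and $x>0$. Therefore $\xi\cdot\eta>0$ at $\sigma$.

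A return to $x=0$ would cost at least $1$ more. So the second piece ends at one of the saddles $(s,\pm\frac14)$, from which the chain descends to $m'$.

**Persistence.** Let $b_j\to b$. By Lemma 4.1, optimal chains for $b_j$ visit no equilibria other than the continuations of those above, once $j$ is large. Suppose that they avoid the continuation of $\sigma$.

Then they contain segments $\psi$ near $\sigma$ of durations $T_j\to\infty$, whose endpoints $x_j,y_j$ converge to points of the two pieces. Use as data the characteristics through these endpoints, and put $\dot w=\dot\psi-b_j(\psi)-2\vartheta$. By (5.2),

$$I(\psi)=S_\sigma(x_j)+U_\sigma(y_j)+\mathcal I+\tfrac14\int|\dot w|^2 .$$

Here $Z\le2\int|\dot w|^2$. By Lemma 5.1(3), for small $r$ and large $j$,

$$\mathcal I\ge ce^{-\lambda T_j}-\tfrac14\int|\dot w|^2 .$$

So the segment is strictly more expensive than the route through $\sigma$. This contradicts optimality.

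Hence, for all drifts near $b$, every optimal chain stops at $\sigma$. It then climbs to a second saddle, because the flow from $\sigma$ leads only to $m$ and there are no saddle connections. In (2.2) we get $\gamma_1=\frac12$ and $\gamma_2=0$. Theorem 3.1 completes the proof. ∎
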